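# Distance Queries from Sampled Data: The Optimal Competitive Ratio

Claude

*Autonomous unpublished manuscript*

## Abstract

Distances between data sets can be estimated from weighted samples by summing unbiased nonnegative estimates, one for each key. In general no such estimator has minimum variance on all data. Estimators are therefore compared by their competitive ratio: the worst case, over the data, of the expectation of the square divided by the least value attainable on that data.

The smallest ratio that can be guaranteed for every monotone estimation problem was known to lie between 1.44 and 3.375. We show that it is exactly
$$\min_{x>0}\frac{e^x-1}{x^2}=1.5441\ldots$$
An explicit estimator attains this ratio. It applies to $L_p^p$ distances over coordinated samples for every $p>0$, any number of instances and any thresholds, and to two independently sampled instances. For every $p$, the constant is best possible already for $L_p^p$ over coordinated PPS samples. We also determine the optimal ratio for every moment $\alpha>1$, and show that it equals the optimal competitive ratio of online speed scaling with deadlines.

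## 1 Introduction

Traffic logs, term counts and sensor readings assign values to the same keys at different times or places. Each assignment is an *instance*, and often only a weighted sample of each instance is kept. A distance query selects a set of keys and asks for the sum, over these keys, of
$$\mathrm{RG}_p(\boldsymbol v)=(\max(\boldsymbol v)-\min(\boldsymbol v))^p ,$$
where $\boldsymbol v$ lists the values of the key in the instances. For two instances this sum is the $p$th power of the $L_p$ distance.

Cohen [5] answers such queries by summing unbiased nonnegative estimates of $\mathrm{RG}_p$. An estimator tuned to similar instances loses accuracy on dissimilar ones, and conversely. This leads to *variance competitiveness* [8]. An estimator is $c$-competitive if, on every $\boldsymbol v$, the expectation of its square is at most $c$ times the least that any unbiased nonnegative estimator attains on $\boldsymbol v$.

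Over coordinated samples, the L\* estimator is 4-competitive [6]. With equal thresholds its ratio is 2 for $p=1$ and 2.5 for $p=2$ [5]. Coordinated sampling of one key is an example of a *monotone estimation problem*. Cohen [7] asked for the *universal ratio*, the smallest $c$ that can be achieved on all such problems. She gave an upper bound of 3.375 and, by computer search, a lower bound of 1.44.

**Contributions:** We determine the universal ratio, for the second moment and for every moment $\alpha>1$. It is
$$c_\alpha=(\alpha-1)^{\alpha-1}\min_{x>0}\frac{e^x-1}{x^\alpha},\qquad c_2=1.5441\ldots,\quad c_3=2.814\ldots \tag{1}$$

The upper bound is attained by a new estimator, which we call the *layered estimator*. It divides the estimated quantity among a continuum of layers, and each layer reports its share at a bounded rate. The matching lower bound holds for $\mathrm{RG}_p$, for each $p>0$, with finitely many instances and suitable thresholds.

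The guarantee carries over to two independently sampled instances, for which [5] states no competitive ratio. The same arguments settle the competitive ratio of the speed scaling problem of Yao, Demers and Shenker [12].

| Problem (second moment) | Earlier bounds | This paper |
|---|---|---|
| All monotone estimation problems | between 1.44 and 3.375 [7] | exactly $c_2$ |
| $\mathrm{RG}_p$, coordinated, worst case over thresholds and number of instances | at most 3.375 [7] | exactly $c_2$, for each $p$ |
| $\mathrm{RG}_p$, two independent samples | none stated in [5] | at most $c_2$ |
| Online speed scaling | between $e/2$ and 2.4 [1] | exactly $c_2$ |

A particular problem may admit a ratio below $c_2$. For equal thresholds that are at least $\max(\boldsymbol v)$, a numerical search in [5] reports optimal ratios of 1.204 for $p=1$ and 1.35 for $p=2$. We do not compute such problem-specific optima.

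**Roadmap:** Section 2 gives definitions and the main theorem. Sections 3 and 4 prove its two parts. Section 5 treats independent samples, Section 6 treats speed scaling, and Section 7 discusses earlier work.

## 2 Preliminaries

**Sampling.** With PPS sampling of $r$ instances, entry $i$ of $\boldsymbol v\in\mathbb R^r_{\ge0}$ is sampled if and only if $v_i\ge\tau_iu_i$. Here $\tau_i>0$ is a threshold and $u_i$ is a uniform seed in $(0,1]$. The *outcome* consists of the seeds and the sampled entries. Sampling is *independent* if the seeds are independent, and *shared-seed* (coordinated) if they all equal one seed $u$.

More generally, a *monotone estimation problem* [6] has a domain $\mathbf V$, a function $f:\mathbf V\to[0,\infty)$, and an outcome $S(u,\boldsymbol v)$ that includes the uniform seed $u$. The set of consistent data
$$S^*(u,\boldsymbol v)=\{\boldsymbol w\in\mathbf V: S(u,\boldsymbol w)=S(u,\boldsymbol v)\}$$
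is required to be nondecreasing in $u$. Shared-seed sampling has this property.

**Estimators.** Throughout, an *estimator* is a nonnegative function $\hat f$ of the outcome that is unbiased on all data: $\int_0^1\hat f(S(u,\boldsymbol v))\,du=f(\boldsymbol v)$. For $\alpha>1$ let
$$\mathrm{OPT}_\alpha(\boldsymbol v)=\inf_{\hat f}\int_0^1\hat f(S(u,\boldsymbol v))^\alpha\,du ,$$
where the infimum is over all estimators. An estimator is *$c$-competitive for the $\alpha$th moment* if its $\alpha$th moment on every $\boldsymbol v$ is at most $c\,\mathrm{OPT}_\alpha(\boldsymbol v)$. By Jensen's inequality, additional randomization does not help an estimator.

**The lower bound function.** For fixed data $\boldsymbol v$, write
$$F(u)=\inf\{f(\boldsymbol w):\boldsymbol w\in S^*(u,\boldsymbol v)\}.$$
This function is nonincreasing, and the outcome at seed $u$ determines its restriction to $[u,1]$.

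Any $\boldsymbol w\in S^*(u,\boldsymbol v)$ has the same outcomes as $\boldsymbol v$ on $[u,1]$. Hence every estimator satisfies
$$\int_u^1\hat f(S(x,\boldsymbol v))\,dx\le F(u). \tag{2}$$
So an estimator can exist only if $F(0^+)=f(\boldsymbol v)$ for all $\boldsymbol v$, which we assume from now on. The assumption holds for $\mathrm{RG}_p$ under shared-seed PPS sampling, because consistent vectors differ by at most $u\max_i\tau_i$ in each entry.

Let $H$ be the lower convex hull of the graph of $F$ together with the point $(1,0)$. We use the following result of Cohen and Kaplan [8]; see [7, Section 2] for general monotone problems.

> Under the assumption above, for each $\boldsymbol v$ there is an estimator whose value on $S(u,\boldsymbol v)$ is $-H'(u)$ for almost all $u$.

We describe the hull through the intercepts of its supporting lines:
$$Y(z)=\min\Big\{z,\ \inf_{0<x\le1}\big(F(x)+zx\big)\Big\}=\min_{0\le x\le 1}\big(H(x)+zx\big),\qquad z>0 .$$
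The function $Y$ is continuous and nondecreasing, with $Y(0^+)=0$ and $Y(\infty)=f(\boldsymbol v)$.

**Lemma 2.1.** For every $\alpha>1$,
$$\mathrm{OPT}_\alpha(\boldsymbol v)=\alpha(\alpha-1)\int_0^\infty z^{\alpha-2}\big(f(\boldsymbol v)-Y(z)\big)\,dz .$$

*Proof.* Let $g(u)$ be the value of an estimator on $S(u,\boldsymbol v)$. Pointwise,
$$g^\alpha=\alpha(\alpha-1)\int_0^\infty z^{\alpha-2}(g-z)^+\,dz .$$
By (2), for every $x$,
$$\int_0^1(g-z)^+du\ge\int_0^x(g-z)\,du\ge f(\boldsymbol v)-F(x)-zx .$$
The left side is also at least $f(\boldsymbol v)-z$. It is therefore at least $f(\boldsymbol v)-Y(z)$.

For the nonincreasing function $g=-H'$, the left side equals $\max_x\,(f(\boldsymbol v)-H(x)-zx)=f(\boldsymbol v)-Y(z)$. ∎

**The constant.** The minimum in (1) is attained at the unique positive root $x_\alpha$ of
$$xe^x=\alpha(e^x-1). \tag{3}$$
Indeed, $x/(1-e^{-x})$ increases from 1 to $\infty$. This also shows that $xe^x<\alpha(e^x-1)$ for $0<x<x_\alpha$. From (3) and $e^x-1>x$ we get $x_\alpha>\ln\alpha$. For the second moment, $x_2=1.5936\ldots$

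**Theorem 2.2.** Let $\alpha>1$.

1. Every monotone estimation problem that has an estimator has one that is $c_\alpha$-competitive for the $\alpha$th moment.
2. For every $p>0$ and $c<c_\alpha$, there are $r$ and $\tau_1,\dots,\tau_r$ such that no estimator of $\mathrm{RG}_p$ over shared-seed PPS samples is $c$-competitive for the $\alpha$th moment. This holds both on the domain $\mathbb R^r_{\ge0}$ and on a finite subset of it.

## 3 Shared-seed sampling: the layered estimator

Think of the seed as decreasing from 1 to 0. As it decreases, $F(u)$ grows, and by (2) the cumulative estimate must stay below $F(u)$ while ending at $f(\boldsymbol v)$.

Fix a parameter $b>1$. *Layer* $z$ is responsible for the part of $F$ between heights $Y(z/b)$ and $Y(z)$. It reports this part as early as it can, subject to a rate limit of $z$. The estimator averages the layers with weight $dz/(z\ln b)$.

**Definition.** For $z>0$ and $u\in(0,1]$ let
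$$
\begin{aligned}
W_z&=Y(z)-Y(z/b),\\
G_z(u)&=\min\{F(u),Y(z)\}-\min\{F(u),Y(z/b)\},\\
P_z(u)&=\min\Big\{z(1-u),\ \inf_{u\le x\le1}\big(G_z(x)+z(x-u)\big)\Big\},\\
M(u)&=\frac1{\ln b}\int_0^\infty P_z(u)\,\frac{dz}{z}.
\end{aligned}
$$
Here $W_z$ is the total share of layer $z$, $G_z(u)$ is the part of it certified at seed $u$, and $P_z(u)$ is the part reported so far. The *layered estimate* is 0 at $u=1$, and otherwise
$$\hat f^{(b)}(S(u,\boldsymbol v))=\limsup_{h\downarrow0}\frac{M(u)-M(u+h)}{h}.$$

Although $Y$ depends on all of $F$, the estimate depends only on the outcome. Seeds $x<u$ have $F(x)\ge F(u)$, so
$$\min\{F(u),Y(z)\}=\min\Big\{F(u),\ z,\ \inf_{u\le x\le1}\big(F(x)+zx\big)\Big\}. \tag{4}$$
Thus $F$ on $[u,1]$ determines $G_z$, $P_z$ and $M$ on $[u,1]$.

**Lemma 3.1.** The function $P_z$ is nonincreasing and $z$-Lipschitz, with $P_z(1)=0$ and $P_z(0^+)=W_z$.

*Proof.* The function $G_z$ is nonincreasing and takes values in $[0,W_z]$. So $P_z(1)=0$ and $0\le P_z\le G_z\le W_z$.

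Let $u<u'$. Each term in the minimum defining $P_z(u')$ appears in that for $P_z(u)$, increased by $z(u'-u)$. The remaining terms have $x\in[u,u')$ and are at least $G_z(u')\ge P_z(u')$. Hence
$$P_z(u')\le P_z(u)\le P_z(u')+z(u'-u).$$

By the definition of $Y$, we have $F(x)\ge Y(z)-zx$, and so $G_z(x)\ge W_z-zx$. Also $W_z\le Y(z)\le z$. Therefore $P_z(u)\ge W_z-zu$, which gives $P_z(0^+)=W_z$. ∎

We need one identity. If $a$ is nondecreasing and bounded with $a(0^+)=0$, then
$$\int_0^\infty\big(a(z)-a(z/b)\big)\frac{dz}z=a(\infty)\ln b . \tag{5}$$
To see this, note that the integral over $[\epsilon,T]$ equals $\int_{T/b}^{T}a(z)\,dz/z-\int_{\epsilon/b}^{\epsilon}a(z)\,dz/z$.

**Theorem 3.2.** The layered estimate is nonnegative and unbiased. For every $\alpha>1$ and every $\boldsymbol v$,
$$\int_0^1\hat f^{(b)}(S(u,\boldsymbol v))^\alpha\,du\le\frac{b^{\alpha-1}-1}{(\alpha-1)(\ln b)^\alpha}\,\mathrm{OPT}_\alpha(\boldsymbol v).$$

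*Proof.* If $z\ge bF(u)/u$, then (4) gives $Y(z/b)\ge F(u)$, so $P_z=0$ on $[u,1]$. With Lemma 3.1, this shows that $M$ is nonincreasing and Lipschitz on each interval $[u,1]$. The estimate is therefore finite and nonnegative, and it equals $-M'$ almost everywhere.

Let $\theta_z(u)=-P_z'(u)/z$. By Lemma 3.1 and Fubini's theorem, $0\le\theta_z\le1$ and
$$\hat f^{(b)}(S(u,\boldsymbol v))=\frac1{\ln b}\int_0^\infty\theta_z(u)\,dz\ \ \text{a.e.},\qquad\int_0^1\theta_z(u)\,du=\frac{W_z}z. \tag{6}$$
Unbiasedness follows from (6) and from (5) with $a=Y$.

For fixed $u$, put $\Theta(z)=\int_0^z\theta_y(u)\,dy$. Since $\Theta(z)\le z$,
$$\Theta(\infty)^\alpha=\int_0^\infty\alpha\,\Theta(z)^{\alpha-1}\theta_z(u)\,dz\le\int_0^\infty\alpha z^{\alpha-1}\theta_z(u)\,dz .$$
Integrating over $u$ and using (6), the $\alpha$th moment is at most
$$\frac{\alpha}{(\ln b)^\alpha}\int_0^\infty z^{\alpha-2}W_z\,dz .$$

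We may assume $\mathrm{OPT}_\alpha(\boldsymbol v)<\infty$. With $\Delta(z)=f(\boldsymbol v)-Y(z)$, we have $W_z=\Delta(z/b)-\Delta(z)$. A change of variables and Lemma 2.1 give
$$\int_0^\infty z^{\alpha-2}W_z\,dz=(b^{\alpha-1}-1)\int_0^\infty z^{\alpha-2}\Delta(z)\,dz=\frac{b^{\alpha-1}-1}{\alpha(\alpha-1)}\,\mathrm{OPT}_\alpha(\boldsymbol v).\qquad∎$$

Taking $b=e^{x_\alpha/(\alpha-1)}$ makes the ratio equal to $c_\alpha$. This proves part 1 of Theorem 2.2. For the second moment, $b=4.9215\ldots$

**The special case $p=1$ with equal thresholds.** Suppose $m=\max(\boldsymbol v)\le\tau$, and consider an outcome in which the maximum is sampled but the minimum is not. We may compute the estimate using a consistent vector with minimum 0. Then $F(u)=(m-u\tau)^+$ and $Y(z)=m\min\{z/\tau,1\}$.

Put $y=u\tau/m$. A layer $z\le\tau$ reports at full rate when $1-by<z/\tau<b(1-y)$. A layer $z>\tau$ keeps pace with $F$, at rate $\tau$, when $z/\tau<b(1-y)$. By (6), the estimate is
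$$\frac{\tau}{\ln b}\Big(\min\{1,b(1-y)\}-(1-by)^++\big(\ln(b(1-y))\big)^+\Big).$$

The layered estimator need not be admissible. For example, once the outcome reveals $\boldsymbol v$, the remaining estimates can be replaced by their average. Such improvements preserve Theorem 3.2.

## 4 Shared-seed sampling: a matching lower bound

We construct a finite family of data vectors and a distribution on it. The distribution makes a certain weight $\mu(u)$ a martingale as $u$ decreases. Consequently $\mathsf E\int\mu\hat f\,du$ is the same for all estimators, and Hölder's inequality bounds their moments from below.

Fix $q>1$ and integers $K,N\ge1$, and let $Q=q^{\alpha-1}$.

**Paths.** A *path* is a sequence of integers $\omega=(j_1,\dots,j_\ell)$ with $0\le\ell\le N$ and $n\le j_n\le n+K-1$. It determines seeds $u_n$, jumps $D_n$, and auxiliary seeds $s^n_i$ for $i\ge n$. We start with
$$u_0=1,\qquad D_0=1,\qquad s^0_i=1-q^{-i},$$
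and for $1\le n\le\ell$ we set
$$u_n=s^{n-1}_{j_n},\qquad D_n=q^ns^{n-1}_n,\qquad s^n_i=\min\{s^{n-1}_i,u_n\}-q^{-i}D_n. \tag{7}$$
Put $u_{\ell+1}=0$, and $D_n=0$ for $n>\ell$.

To interpret (7), imagine a server that processes the jumps at rate $q^i$. It would run out of work at seed $s^n_i$ if no jump followed the $n$th. Jump $n$ arrives when server $j_n$ runs out of work, and it is just large enough to keep server $n$ busy until seed 0.

**Lemma 4.1.** For $0\le m\le n\le\ell$:

- (a) $0=s^n_n<s^n_{n+1}<\dots<u_n$. In particular, $u_0>\dots>u_\ell>0$ and $D_n>0$.
- (b) $D_m+\dots+D_n\le q^nu_m$.
- (c) $q^nu_n\le\frac q{q-1}D_n$.

*Proof.* (a) We use induction on $n$. Since $j_n\ge n$, we have $u_n\ge s^{n-1}_n>0$, so $D_n>0$ and $s^n_n=0$. In (7), the minimum is at most $u_n$ and nondecreasing in $i$, while $-q^{-i}D_n$ is negative and strictly increasing in $i$.

(b) Iterating (7) gives $0=s^n_n\le u_m-q^{-n}(D_m+\dots+D_n)$.

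(c) The case $n=0$ is immediate. Let $R^n_i=q^i(u_n-s^n_i)$. Then $R^0_i=1$ and
$$R^n_i=\big(R^{n-1}_i-q^i(u_{n-1}-u_n)\big)^++D_n ,$$
so $R^n_i$ is nonincreasing in $i$. Hence $R^{n-1}_n\le R^{n-1}_{n-1}=q^{n-1}u_{n-1}$, and
$$D_n=q^nu_{n-1}-R^{n-1}_n\ge(1-1/q)\,q^nu_{n-1}\ge(1-1/q)\,q^nu_n.\qquad∎$$

We call $(u_{n+1},u_n]$ *stage* $n$. For $u$ in stage $n$, the *history at $u$* is the prefix $(j_1,\dots,j_n)$. Define
$$F_\omega(u)=\sum_{n:\,u_n\ge u}D_n,\qquad f_\omega=\sum_nD_n,\qquad\Lambda_\omega=\sum_nQ^nD_n .$$

**The data vectors.** For a path $\eta$, let $u(\eta)$ be its last positive seed and let $a_\eta=1+f_\eta^{1/p}$. Create one instance for each path $\eta$, with threshold $\tau_\eta=a_\eta/u(\eta)$. Add one extra instance with threshold 1.

The vector $\boldsymbol v^\omega$ has entry $a_\eta$ in instance $\eta$ when $\eta$ is a prefix of $\omega$, including the empty prefix and $\omega$ itself. All its other entries are 1. Thus $\mathrm{RG}_p(\boldsymbol v^\omega)=f_\omega$. Let $\mathbf V\subseteq\mathbb R^r_{\ge0}$ be any domain that contains all these vectors.

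**Lemma 4.2.** The outcome $S(u,\boldsymbol v^\omega)$ is determined by $u$ and the history at $u$. The lower bound function of $\boldsymbol v^\omega$ is $F_\omega$, and
$$\mathrm{OPT}_\alpha(\boldsymbol v^\omega)\le\alpha\Lambda_\omega-(\alpha-1).$$

*Proof.* If $u>u(\eta)$, entry $\eta$ is not sampled, whichever of its two values it has. If $u\le u(\eta)$, the history determines whether $\eta$ is a prefix of $\omega$, and hence determines the entry. This proves the first claim.

Let $\eta$ be the history at $u$. The outcome contains the value $a_\eta$ and the extra entry 1, so every consistent vector has $\mathrm{RG}_p\ge f_\eta=F_\omega(u)$. Equality holds for the consistent vector $\boldsymbol v^\eta$.

For this lower bound function,
$$Y(z)=\min_{0\le m\le\ell+1}\,(D_0+\dots+D_{m-1}+zu_m).$$
So $Y(z)=z$ for $z\le1$. Lemma 4.1(b) gives $Y(q^n)\ge D_0+\dots+D_n$ for $n\le\ell$. Therefore
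$$f_\omega-Y(z)\le(1-z)^++\sum_{n\ge1}D_n\mathbf 1[z<q^n].$$
Lemma 2.1 now gives $\mathrm{OPT}_\alpha(\boldsymbol v^\omega)\le1+\alpha(\Lambda_\omega-1)$. ∎

**The fastest busy server.** For $u$ in stage $n$, let $\zeta(u)=q^i$, where $i$ is the largest index in $\{n,\dots,n+K\}$ with $s^n_i<u$. This value is determined by $u$ and the history at $u$.

**Lemma 4.3.** For every path and every $\gamma>0$,
$$\int_0^1\zeta^\gamma\,du=q^{-\gamma}+(1-q^{-\gamma})\sum_nD_n\sum_{i=n}^{n+K}q^{i(\gamma-1)} .$$

*Proof.* Fix $i\ge0$. Let $T_i$ be the measure of $\{u:\zeta(u)\ge q^i\}$, and let $m=\max\{0,i-K\}$. We claim that
$$T_i=q^{-i}(D_m+\dots+D_i). \tag{8}$$
Stages before $m$ contribute nothing to $T_i$. In particular, both sides vanish if $\ell<m$.

Otherwise let $k=\min\{i,\ell\}$, and put $t_n=u_n-s^n_i$ for $m\le n\le k$. Then $t_m=q^{-i}D_m$. This is immediate for $m=0$. For $m\ge1$ we have $j_m<i$, so $u_m<s_i^{m-1}$, and it follows from (7).

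A stage $n$ with $m\le n<k$ contributes
$$t_n-(u_{n+1}-s^n_i)^+=t_n-t_{n+1}+q^{-i}D_{n+1}.$$
The stages from $k$ onward contribute $t_k$ in total. Indeed, if $k=i$, then $s^i_i=0$ and $\zeta\ge q^i$ on all of $(0,u_i]$. If $k=\ell<i$, the contributing seeds are $(s^\ell_i,u_\ell]$. Summing proves (8).

Finally, $\zeta\ge1$, so
$$\int_0^1\zeta^\gamma du=q^{-\gamma}+\sum_{i\ge0}(q^{i\gamma}-q^{(i-1)\gamma})T_i .$$
Substituting (8) completes the proof. ∎

**The distribution.** We grow a random path, starting from the empty one. At length $n<N$, toss coins for $j=n+K,\,n+K-1,\dots,n+1$ in this order, until one shows heads. Coin $j$ shows heads with probability
$$\frac{Q^j-Q^{j-1}}{Q^{n+K+1}-Q^{j-1}}. \tag{9}$$
If coin $j$ shows heads, append $j_{n+1}=j$. If all coins show tails, or the length reaches $N$, the path ends.

Place coin $j$ of stage $n$ at the seed $s^n_j$. The coins are then tossed in decreasing order of seed. The history at $u$ records exactly the results of the coins placed at seeds that are at least $u$.

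Let $\mu(u)=\zeta(u)^{\alpha-1}$ in stages $n<N$, and let $\mu(u)=Q^{N+K}$ in stage $N$. Thus $\mu\ge\zeta^{\alpha-1}$, and $\mu(u_n)=Q^{n+K}$.

As $u$ decreases, $\mu$ changes only at coins. At coin $j$ of stage $n$ it moves from $Q^j$ to $Q^{n+K+1}$ on heads, and to $Q^{j-1}$ on tails. By (9), its expectation is unchanged. So $\mu$ is a martingale with finitely many steps. Denote its final value by $\mu_*$, and let $\Lambda=\mathsf E\Lambda_\omega$.

Two consequences follow. First, if $g(u)\ge0$ is determined by $u$ and the history at $u$, then
$$\mathsf E\int_0^1\mu g\,du=\mathsf E\Big[\mu_*\int_0^1g\,du\Big]. \tag{10}$$
Second, $\mathsf E\mu_*=Q^K$, and conditioning on the first $n$ terms of the path gives $\mathsf E[\mu_*D_n]=Q^{n+K}\,\mathsf ED_n$. Hence
$$\mathsf E[\mu_*f_\omega]=Q^K\Lambda. \tag{11}$$

Put
$$A=(1-q^{-\alpha})\sum_{i=0}^KQ^i,\qquad B=(1-q^{-1})(K+1)Q^K .$$

**Lemma 4.4.** If $A>B$, then for all sufficiently large $N$,
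$$\mathsf E\int_0^1\mu^{\alpha/(\alpha-1)}\,du\le1+A\Lambda .$$

*Proof.* Apply Lemma 4.3 with $\gamma=\alpha$ and with $\gamma=1$. Together with (10) and (11), this gives
$$q^{-\alpha}+A\Lambda=\mathsf E\int_0^1\zeta^\alpha du\le\mathsf E\int_0^1\mu\zeta\,du=Q^K/q+B\Lambda .$$
Since $A>B$, the quantity $\Lambda$ is bounded independently of $N$.

Now $\Lambda=\sum_{n\le N}\sigma_n$, where $\sigma_n=Q^n\,\mathsf ED_n$ is the same for all $N\ge n$. Therefore $\sigma_N\to0$.

Outside stage $N$, we have $\mu^{\alpha/(\alpha-1)}=\zeta^\alpha$. If stage $N$ is reached, it contributes $q^{\alpha(N+K)}u_N$ to the integral. By Lemma 4.1(c),
$$\mathsf E\int_0^1\mu^{\alpha/(\alpha-1)}du\le q^{-\alpha}+A\Lambda+\frac{q^{\alpha K+1}}{q-1}\,\sigma_N .$$
The claim follows because $q^{-\alpha}<1$. ∎

*Proof of part 2 of Theorem 2.2.* Suppose $A>B$ and $A\ge\alpha$, and choose $N$ as in Lemma 4.4. Let $g(u)$ be the value of a $c$-competitive estimator on $S(u,\boldsymbol v^\omega)$.

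By Lemma 4.2, identity (10) applies to $g$. Unbiasedness and (11) give $\mathsf E\int\mu g\,du=Q^K\Lambda$. Competitiveness and Lemma 4.2 give $\mathsf E\int g^\alpha du\le c(\alpha\Lambda-\alpha+1)$. By Hölder's inequality and Lemma 4.4,
$$
\begin{aligned}
(Q^K\Lambda)^\alpha&\le c\,(\alpha\Lambda-\alpha+1)(1+A\Lambda)^{\alpha-1}\\
&=c\,\alpha A^{\alpha-1}\Lambda^\alpha\Big(1-\frac{\alpha-1}{\alpha\Lambda}\Big)\Big(1+\frac1{A\Lambda}\Big)^{\alpha-1}\\
&\le c\,\alpha A^{\alpha-1}\Lambda^\alpha .
\end{aligned}
$$
The last step uses $\Lambda\ge1$, $1+t\le e^t$ and $A\ge\alpha$. Thus
$$c\ge\frac{Q^{\alpha K}}{\alpha A^{\alpha-1}}. \tag{12}$$

It remains to choose the parameters. Fix $x\in(\ln\alpha,x_\alpha)$, set $Q=e^{x/K}$, and let $K\to\infty$. Then
$$A\to\frac{\alpha(e^x-1)}{\alpha-1},\qquad B\to\frac{xe^x}{\alpha-1}.$$
For large $K$ we have $A>B$ because $x<x_\alpha$, and $A>\alpha$ because $x>\ln\alpha$. The right side of (12) tends to
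$$\frac{(\alpha-1)^{\alpha-1}e^{\alpha x}}{\alpha^\alpha(e^x-1)^{\alpha-1}} .$$
By (3), this tends to $c_\alpha$ as $x\uparrow x_\alpha$. So every $c<c_\alpha$ is excluded by some finite $K$ and $N$. ∎

## 5 Independent PPS sampling

Independent sampling has several seeds and is not a monotone problem. For two instances, however, the estimation of $\mathrm{RG}_p$ reduces to one. Competitiveness is defined as before, with expectations over both seeds.

**Theorem 5.1.** For all $p>0$, $\alpha>1$ and $\tau_1,\tau_2>0$, there is an estimator of $|v_1-v_2|^p$ over independent PPS samples that is $c_\alpha$-competitive for the $\alpha$th moment.

*Proof.* For $a>0$ and $j\in\{1,2\}$, let $\mathcal P_{j,a}$ be the following monotone problem. The domain is $y\in[0,a]$, the function is $(a-y)^p$, and $y$ is sampled when $y\ge\tau_ju_j$. Let $\hat f_{j,a}$ be its $c_\alpha$-competitive layered estimator.

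If no entry is sampled, output 0. Otherwise let $i$ be the index of a largest sampled entry, let $a$ be its value, and let $j$ be the other index. Output $\hat f_{j,a}$, evaluated on the outcome of entry $j$, divided by $\min\{1,a/\tau_i\}$.

If $v_1=v_2$, the estimate is always 0. By symmetry, assume $v_1=a>v_2$, and put $\pi=\min\{1,a/\tau_1\}$. When only entry 2 is sampled, $\tau_1u_1>v_2$. The lower bound in $\mathcal P_{1,v_2}$ is then 0, and so is the estimate. The estimate therefore equals $\mathbf 1[u_1\le\pi]\,\hat f_{2,a}/\pi$. It is unbiased, and its $\alpha$th moment is at most
$$c_\alpha\,\pi^{1-\alpha}\,\mathrm{OPT}^{\mathcal P_{2,a}}_\alpha(v_2).$$

Now let $\phi$ be any estimator for the two-instance problem. For $y\le a$ and $u_1>\pi$, the data $(a,y)$ and $(y,y)$ give the same outcome. So on data $(a,y)$, the estimator $\phi$ vanishes almost everywhere on $\{u_1>\pi\}$. Hence $\bar\phi=\int_0^\pi\phi\,du_1$ is an estimator for $\mathcal P_{2,a}$. By Jensen's inequality, on data $(a,v_2)$,
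$$\mathsf E\phi^\alpha\ge\pi^{1-\alpha}\,\mathsf E\bar\phi^{\,\alpha}\ge\pi^{1-\alpha}\,\mathrm{OPT}^{\mathcal P_{2,a}}_\alpha(v_2).\qquad∎$$

## 6 Extensions

**Other queries.** Theorem 3.2 uses only the lower bound function. It therefore covers one-sided distances over shared-seed samples. It also covers coordinated bottom-$k$ samples, after conditioning on the seeds of the other keys as in [5].

**Speed scaling.** In the problem of [12], jobs arrive online. Job $j$ has a size $w_j$ and a window $I_j$ from its release time to its deadline. A preemptive processor chooses a speed $s(t)$, must finish each job within its window, and pays the energy $\int s(t)^\alpha dt$.

**Theorem 6.1.** For every $\alpha>1$, the optimal competitive ratio of online speed scaling is $c_\alpha$. It is attained deterministically. The lower bound holds for randomized algorithms, even when all jobs have the same deadline.

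*Proof.* For the lower bound, turn a path $\omega$ into jobs of size $D_n$, released at time $1-u_n$, with deadline 1. An algorithm's expected speed $g(u)$ at time $1-u$ depends only on $u$ and the history. It satisfies $\int g\,du\ge f_\omega$, and the expected energy is at least $\int g^\alpha du$. The negated slope of the lower hull of $F_\omega$ is a feasible offline schedule with energy $\mathrm{OPT}_\alpha(\boldsymbol v^\omega)$. The proof in Section 4 now applies, with $\mathsf E\int\mu g\,du\ge Q^K\Lambda$ in place of equality.

For the upper bound, number the jobs $1,\dots,n$ in order of release, and write $[j]=\{1,\dots,j\}$. For a set $X$ of jobs, let $w(X)$ be its total size and $L(X)$ the length of the union of its windows. We use a classical fact [10]: earliest-deadline-first (EDF) at speed $z$ completes jobs of sizes $a_j$ on time whenever $\sum_{j\in X}a_j\le zL(X)$ for all $X$.

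Define
$$\rho_z(J)=\min_{X\subseteq J}\big(zL(X)+w(J\setminus X)\big),\qquad a_j(z)=\rho_z([j])-\rho_z([j-1]).$$
The function $a_j$ is known when job $j$ arrives. Since $L$ is monotone and submodular, for $z\le z'$ we have
$$z'L(X)+zL(X')\ge zL(X\cup X')+z'L(X\cap X').$$
Applying this to the minimizers for $\rho_{z'}(J)$ and $\rho_z(J')$ gives
$$\rho_{z'}(J)+\rho_z(J')\ge\rho_z(J\cup J')+\rho_{z'}(J\cap J'). \tag{13}$$

With $J=[j]$ and $J'=[j-1]$, inequality (13) shows that $a_j$ is nondecreasing. It is continuous, vanishes at 0, and equals $w_j$ for large $z$. With $z=z'$, inequality (13) shows that $\rho_z$ is submodular. Therefore
$$\sum_{j\in X}a_j(z)\le\sum_{j\in X}\big(\rho_z(X\cap[j])-\rho_z(X\cap[j-1])\big)=\rho_z(X)\le zL(X).$$

Give layer $z$ the amount $a_j(z)-a_j(z/b)\in[0,a_j(z)]$ of job $j$, and let it run EDF at speed $z$. Each layer meets all deadlines. The processor shares its time among jobs so as to execute the average of the layers, with weight $dz/(z\ln b)$. By (5), job $j$ receives exactly $w_j$ within its window.

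Put $Y(z)=\rho_z([n])$, and let $\theta_z(t)$ indicate that layer $z$ is busy at time $t$. Then (6) holds for the processor's speed, with time in place of the seed and $W_z=Y(z)-Y(z/b)$. Also, every feasible speed function $s$ satisfies
$$\int(s-z)^+dt\ge\max_X\big(w(X)-zL(X)\big)=w([n])-Y(z).$$
So the offline energy is at least the integral in Lemma 2.1, with $w([n])$ in place of $f(\boldsymbol v)$. The calculation in Theorem 3.2, with $b=e^{x_\alpha/(\alpha-1)}$, gives the ratio $c_\alpha$. ∎

## 7 Related work

Cohen and Kaplan [8] introduced variance competitiveness, characterized the $\boldsymbol v$-optimal estimates by the lower hull, and gave an 84-competitive estimator. Cohen developed monotone estimation and the L\* estimator [6], and applied them to distances [5]. The closest work is [7], which poses the universal ratio question and obtains 3.375 from a scaled version of L\*. Our definitions come from these papers.

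Reading $1-u$ as time identifies the increments of $F$ with jobs that share a deadline. Under this correspondence, L\* becomes the Optimal Available algorithm of [12], analyzed by Bansal, Kimbrel and Pruhs [2]. The scaled L\* estimator becomes the qOA algorithm of Bansal, Chan, Katz and Pruhs [1].

The bounds for qOA in [1] are 2.4 for $\alpha=2$ and 6.7 for $\alpha=3$. The first is already stronger than the bound in [7], and it is the best earlier upper bound we know for either formulation. The same paper proves a lower bound of $e^{\alpha-1}/\alpha$. The exact value $c_\alpha$ is asymptotic to this lower bound as $\alpha\to\infty$.

Averaging over geometrically spaced guesses with weight $dz/z$ is familiar from randomized doubling [4], where it produces the factor $b/\ln b$ for maximum-type objectives. That factor also appears in the recent fractional scheduling algorithm of Chen and Xiao [3]. The use of a random input in Section 4 follows Yao's principle [11]. The amounts $a_j(z)$ in Section 6 are those of Edmonds' greedy algorithm for polymatroids [9].

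## 8 Conclusion

The universal ratio of monotone estimation is $1.5441\ldots$, and distance estimation over coordinated PPS samples already requires this ratio. The layered estimator attains it using only the lower bound function. Our lower bound uses many instances with different thresholds. It leaves open the optimal ratio for a fixed number of instances, and we do not address independent sampling of three or more instances.
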